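# Asymptotically sharp bounds for k-regular and ℓ-skew embeddings of Euclidean space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(d,k)$ be the least $N$ for which some continuous map $\mathbb R^d\to\mathbb R^N$ sends any $k$ distinct points to linearly independent vectors. For general $d$, the best known lower and upper bounds differ by a factor of up to 2. We prove that $N(d,k)\sim dk$ as $\min(d,k)\to\infty$, and that $N(d,k)=(k-1)d+O_k(\log d)$ when $k$ is a power of 2. We also determine the asymptotics for $\ell$-skew and $k$-regular-$\ell$-skew embeddings. The main tool is a Borsuk–Ulam theorem modulo powers of 2, proved with Morava $E$-theory.

## 1. Introduction

A continuous map $f:\mathbb R^d\to\mathbb R^N$ is *$k$-regular* if it sends any $k$ distinct points to linearly independent vectors. Let $N(d,k)$ be the least $N$ for which such a map exists.

Call a continuous map $f$, of class $C^1$ if $\ell>0$, *$(k,\ell)$-regular* if for all distinct points $p_1,\dots,p_{k+\ell}$ the points $f(p_i)$, $i\le k$, and the affine tangent spaces $f(p_i)+df_{p_i}(\mathbb R^d)$, $i>k$, span an affine subspace of dimension $k+(d+1)\ell-1$. Let $N(d,k,\ell)$ be the least possible target dimension. This class contains the $\ell$-skew embeddings ($k=0$) and the $k$-regular-$\ell$-skew embeddings of [GT, Sto, BLZ]. Clearly $N(d,k)\ge N(d,k,0)$.

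Write $\alpha(k)$ for the number of ones in the binary expansion of $k$, and $\epsilon(k)\in\{0,1\}$ for the parity of $k$.

### Previous results

Boltjanskiĭ, Ryškov and Šaškin [BRS] proved $N(d,2k)\ge(d+1)k$. Cohen and Handel [CH] for $d=2$, and Chisholm [Ch] for $d$ a power of 2, proved
$$N(d,k)\ge d(k-\alpha(k))+\alpha(k).\tag{1}$$
Karasev [Ka] made further Stiefel–Whitney computations. Inequality (1) was claimed for all $d$ in [BLZ], but Blagojević, Cohen, Crabb, Lück and Ziegler showed that the proof is invalid.

Their replacement [BCCLZ, Theorem 6.16] is, to my knowledge, the best general result. For $d=2^t+e$ with $t\ge1$ and $0\le e<2^t$, it gives
$$N(d,k)\ge (d-e-1)(k-\alpha(k))+e(\alpha(k)-\epsilon(k))+k.\tag{2}$$
For $\ell$-skew embeddings into $\mathbb R^N$ it gives
$$N\ge(d-2e-1)(\ell-\alpha(\ell))+(d+1)\ell-1.\tag{3}$$
For $k$-regular-$\ell$-skew embeddings it gives the sum of these two bounds. When $d=2^{t+1}-1$, bound (2) is about $dk/2$ and bound (3) is trivial.

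In the other direction, Buczyński, Januszkiewicz, Jelisiejew and Michałek [BJJM, Theorem 1.1] proved, for $k\ge2$,
$$N(d,k)\le(d+1)(k-1).\tag{4}$$

### New results

**Theorem 1.** Let $d\ge2$ and $k,\ell\ge0$, with $\lfloor k/2\rfloor+\ell\ge1$. Put
$$\lambda=\log_2d,\qquad \mu=k-\alpha(k)+2\ell-\alpha(\ell).$$

* **(a)** $N(d,k,\ell)\ge\mu d-C_{k,\ell}\,\lambda$, where $C_{k,\ell}$ depends only on $k$ and $\ell$.
* **(b)** $N(d,k,\ell)\ge\mu d\,\bigl(1-C\lambda^2\,2^{-\sqrt\lambda}\bigr)$, where $C$ is an absolute constant.
* **(c)** If $(k,\ell)=(2^{j+1},0)$ or $(0,2^j)$ with $j\ge0$, then $N(d,k,\ell)\ge\mu\,(d-12\lambda^2)$.

**Corollary 2.**

1. $N(d,k)\sim dk$ as $\min(d,k)\to\infty$.
2. If $k\ge2$ is a power of 2, then $N(d,k)=(k-1)d+O_k(\log d)$.
3. $N(d,k,\ell)\sim(k+2\ell)d$ as $\min(d,k+\ell)\to\infty$.

For comparison, put $k'=\lfloor k/2\rfloor$. The sum of the bounds (2) and (3) equals
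$$\mu d-2e\bigl(k'-\alpha(k')+\ell-\alpha(\ell)\bigr)+\alpha(k)+\alpha(\ell)-1 .$$
The loss proportional to $e$ is present whenever $k\ge4$ or $\ell\ge2$. Theorem 1(a) replaces it by a logarithmic loss. For each such pair $(k,\ell)$, the new bound is therefore stronger for all $d$ outside a set of density zero.

All constants are effective. For example, if $k\ge8$ is a power of 2, we obtain $N(1023,k)\ge784k$, whereas (2) gives $512k$.

We recover (1) for all $d$ only up to lower-order terms. When $d$ is at or just above a power of 2, bounds (2) and (3) remain better than ours.

### Method and credit

The earlier bounds use Stiefel–Whitney classes, which require certain binomial coefficients to be odd. Theorem 4 below allows them to be divisible by $2^s$, at a cost linear in $s$. Their 2-adic valuations are only logarithmically large, so this cost is small.

For the group $(\mathbb Z/2)^2$, this principle is due to Astey [As] and Davis [Da], who used Brown–Peterson cohomology to study bundles over projective spaces. Ghomi and Tabachnikov [GT] related 2-skew embeddings to that subject. Here we need groups of arbitrary rank.

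Our configurations are a variant of Hưng's epicycles [Hu]. Test maps built from differences of values of $f$ appear for $k=4$ in Frick–Harrison [FrH].

## 2. Triangular systems

Throughout, $\mathbb Z_2$ denotes the 2-adic integers. Let $\mathcal P=\mathbb Z_2[x_1,\dots,x_h]$.

A *triangular system* is a sequence $V_1,\dots,V_h\in\mathcal P$ of homogeneous polynomials of positive degree, where $V_i$ involves only $x_1,\dots,x_i$ and contains $x_i^{\deg V_i}$ with coefficient 1.

Repeated division with remainder shows that the products $x^\beta V^\gamma$, with $0\le\beta_i<\deg V_i$ and $\gamma_i\ge0$, form a $\mathbb Z_2$-basis of $\mathcal P$. Allowing all $\gamma\in\mathbb Z^h$ gives a basis of $\Lambda=\mathcal P[1/(V_1\cdots V_h)]$. Define $\mathcal P$-submodules
$$\Lambda'=\sum_i\mathcal P\Bigl[1\Big/\prod_{j\ne i}V_j\Bigr],\qquad \mathcal N_s=\Lambda'+2^{s+1}\Lambda .$$
The module $\Lambda'$ is spanned by the basis elements with some $\gamma_i\ge0$. Hence it is a direct summand of $\Lambda$ over $\mathbb Z_2$. Also, for $G\in\mathcal P$ and $b_i\ge0$,
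$$G\in(2^{s+1},V_1^{b_1},\dots,V_h^{b_h})\iff G\big/\textstyle\prod_iV_i^{b_i}\in\mathcal N_s.\tag{5}$$
Thus a factor $V_i$ can be cancelled from $G$ by lowering $b_i$. The next lemma removes other factors.

**Lemma 3.** Let $G\in\mathcal P$ be homogeneous of degree $L\le b$ and nonzero modulo 2. If $Gx_h^M\in(2^{s+1},V_1^b,\dots,V_h^b)$, then
$$x_h^{M+L}\in(2^{s+1},V_1^{b-L},\dots,V_h^{b-L}).$$

*Proof.* Put $y=x_h^M/(V_1\cdots V_h)^b$ and $\Pi=x_hV_1\cdots V_h$. By (5), $Gy\in\mathcal N_s$.

The divided derivatives $\partial^{[\beta]}=\partial^\beta/\beta!$ are Taylor coefficients. They therefore preserve every localization of $\mathcal P$, and hence preserve $\mathcal N_s$.

Let $\tau=(\tau_1,\dots,\tau_h)$ be new variables. If a polynomial $U$ divides $\Pi$, then $U(x+\Pi\tau)/U(x)$ is a polynomial in $\tau$ over $\mathcal P$ with constant term 1. Thus $y(x+\Pi\tau)/y(x)\in\mathcal P[[\tau]]$. This says that $\Pi^{|\beta|}\partial^{[\beta]}y\in\mathcal Py$ for all $\beta$.

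The Leibniz rule gives
$$\Pi^{|\beta|}\partial^{[\beta]}(Gy)=\sum_{\gamma\le\beta}\bigl(\Pi^{|\gamma|}\partial^{[\gamma]}G\bigr)\bigl(\Pi^{|\beta-\gamma|}\partial^{[\beta-\gamma]}y\bigr).$$
By induction on $|\beta|$, it follows that $\Pi^{|\beta|}(\partial^{[\beta]}G)\,y\in\mathcal N_s$.

Choose a monomial $x^\beta$ whose coefficient in $G$ is odd. Then $|\beta|=L$ and $\partial^{[\beta]}G\in\mathbb Z_2^\times$. So $\Pi^Ly\in\mathcal N_s$, and (5) finishes the proof. ∎

## 3. A Borsuk–Ulam theorem modulo powers of 2

Let $A=(\mathbb Z/2)^h$. Identify its characters $\chi:A\to\mathbb F_2$ with the linear forms in $\mathbb F_2[x_1,\dots,x_h]$. Let $\mathbb R_\chi$ and $\mathbb C_\chi$ be the lines on which $g$ acts by $(-1)^{\chi(g)}$. Write $S(W)$ for the unit sphere of a representation $W$.

**Theorem 4.** Let $W_i=\bigoplus_{\chi\in\Sigma_i}\mathbb C_\chi$ for $1\le i\le h$, where the $\Sigma_i$ are multisets of characters. Suppose given the following homogeneous elements of $\mathcal P$:

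* a triangular system with $V_i\equiv\prod_{\chi\in\Sigma_i}\chi\pmod 2$;
* a polynomial $\Delta\equiv\prod_{\chi\ne0}\chi\pmod 2$;
* a polynomial $\Gamma\not\equiv0\pmod2$ that is divisible by $\Delta$ and by each $V_i$.

Let $n_i>c\ge0$ be integers. If there is an $A$-equivariant map
$$\prod_{i=1}^hS(n_iW_i)\longrightarrow S\Bigl(M\mathbb C_{x_h}\oplus\bigoplus_{i=1}^h cW_i\Bigr),$$
then for every $s\ge0$,
$$\Gamma^{3s}x_h^M\in\bigl(2^{s+1},V_1^{n_1-c},\dots,V_h^{n_h-c}\bigr)\subset\mathcal P .$$

The case $s=0$ is the usual Fadell–Husseini obstruction [FH].

### Results used in the proof

Let $E$ be Morava $E$-theory of height $h$ at the prime 2, with residue field $\mathbb F_2$. It is an $E_\infty$-ring spectrum [GH], with
$$\pi_*E=E_0[u^{\pm1}],\qquad |u|=2,\qquad E_0=\mathbb Z_2[[u_1,\dots,u_{h-1}]].$$
Put $u_0=2$ and $u_h=1$. Its formal group law $F$ is obtained from the universal 2-typical law by sending the Araki generator $v_i$ to $u_i$ for $i\le h$, and to $0$ for $i>h$. Thus
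$$[2](t)=u_0t+_Fu_1t^2+_F\dots+_Fu_ht^{2^h}.$$
Let $e_\chi\in E_0[[x_1,\dots,x_h]]$ be the $F$-sum of the variables occurring in $\chi$.

We use Drinfeld's theorem on level structures ([Dr, Proposition 4.3]; see also [Str]), in this form:

> There is a quotient $D$ of $E_0[[x_1,\dots,x_h]]$ that is a regular local ring of dimension $h$, has maximal ideal $\mathfrak n=(x_1,\dots,x_h)$, and satisfies
> $$[2](t)=(\text{unit})\cdot\prod_\chi(t-e_\chi)\quad\text{in }D[[t]].\tag{6}$$

We also need a consequence of the standard theory of regular quotients (cf. [EKMM, Chapter V]). Here $R/b$ is the cofibre of multiplication by $b$ on $R$.

**Lemma 5.** Let $R$ be an $E_\infty$-ring with $\pi_*R=R_0[u^{\pm1}]$, where $|u|=2$ and $R_0$ is a domain. Let $J\subset R_0$ be generated by a regular sequence, and let $b_1,\dots,b_j\in J$. Then the kernel of
$$R_0\to\pi_0(R/b_1\wedge_R\dots\wedge_RR/b_j)$$
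is contained in $J$.

*Proof.* For $0\ne\theta\in R_0$ we have $\pi_1(R/\theta)=0$. So an $R$-module endomorphism of $R/\theta$ is determined up to homotopy by its restriction to $R$. In particular, $\theta$ acts as zero on $R/\theta$.

Let $\mathcal Q$ be the smash product over $R$ of the modules $R/\theta$, as $\theta$ runs through the regular sequence. Then $\pi_0\mathcal Q=R_0/J$. The ring homomorphism $R_0\to[\mathcal Q,\mathcal Q]_R$ kills each $\theta$, so it kills $J$.

Consequently $\mathcal Q\to\mathcal Q\wedge_RR/b$ has a retraction for every $b\in J$. By induction, so does $\mathcal Q\to\mathcal Q\wedge_RR/b_1\wedge_R\dots\wedge_RR/b_j$. An element of the stated kernel therefore maps to zero in $\pi_0\mathcal Q$. ∎

### Proof of Theorem 4

**Step 1: a relation in $D$.** Embed $A$ in $\mathbb T=(S^1)^h$, with coordinate characters $L_1,\dots,L_h$. Extend $\mathbb C_\chi$ to $\mathbb T$ as the tensor product of those $L_i$ for which $x_i$ occurs in $\chi$.

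Let $R$ be the function spectrum $E^{B\mathbb T_+}$, so that $R_0=E_0[[x_1,\dots,x_h]]$. The Euler class of $W_i$ is $\widetilde V_i=\prod_{\chi\in\Sigma_i}e_\chi$.

Put $X=\prod_iS(n_iW_i)$. Then
$$\mathbb T\times_AX\cong\mathbb T/A\times X=\prod_iS(L_i^{\otimes2})\times\prod_iS(n_iW_i).$$
By the Gysin cofibre sequences, the Borel $E$-cohomology spectrum of this $\mathbb T$-space is the smash product over $R$ of the modules $R/[2](x_i)$ and $R/\widetilde V_i^{n_i}$. The assumed map induces a $\mathbb T$-map from this space to the target sphere. So the Euler class $x_h^M\prod_i\widetilde V_i^c$ vanishes in this cohomology.

In $\operatorname{gr}_{\mathfrak n}D=\mathbb F_2[x_1,\dots,x_h]$, the initial form of $\widetilde V_i$ is $V_i\bmod2$. By triangularity, the $\widetilde V_i^{n_i}$ form a system of parameters of $D$, hence a regular sequence. The kernel of the surjection $R_0\to D$ of regular local rings is also generated by a regular sequence. By (6), it contains every $[2](x_i)$.

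Apply Lemma 5 to the preimage $J$ of the ideal $(\widetilde V_1^{n_1},\dots,\widetilde V_h^{n_h})\subset D$. We obtain
$$x_h^M\prod_i\widetilde V_i^c\in(\widetilde V_1^{n_1},\dots,\widetilde V_h^{n_h})\subset D.\tag{7}$$

**Step 2: lifting the relation.** Put $w=2^h-1=\deg\Delta$.

By (6), for $j\le2^h$ the coefficient of $t^j$ in $[2](t)$ lies in $\mathfrak n^{2^h-j}$. The coefficient of $t^{2^i}$ is congruent to $u_i$ modulo $(u_0,\dots,u_{i-1})$. By induction, $u_i\in\mathfrak n^{2^h-2^i}$. In particular, $2\in\mathfrak n^w$.

By homogeneity of the universal law, the coefficient of $t_1^at_2^b$ in $F(t_1,t_2)-t_1-t_2$ lies in the ideal generated by the $u_i$ with $2^i\le a+b$. Hence
$$t_1+_Ft_2\equiv t_1+t_2\pmod{\mathfrak n^{w+1}}\qquad(t_1,t_2\in\mathfrak n).$$
Together with $2\in\mathfrak n^w$, this gives
$$\widetilde V_i\equiv V_i\pmod{\mathfrak n^{\deg V_i+w}},\qquad\prod_{\chi\ne0}e_\chi\equiv\Delta\pmod{\mathfrak n^{2w}}.$$

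The map $\mathbb Z_2[[x_1,\dots,x_h]]\to D$ is onto. We can therefore lift $\widetilde V_i$ and $\prod_{\chi\ne0}e_\chi$ to power series
$$\widehat V_i=V_i+(\text{terms of degree}\ge\deg V_i+w),\qquad\widehat\Delta=\Delta+(\text{terms of degree}\ge2w).\tag{8}$$

The linear coefficient of (6) shows that $2-\Theta$ maps to zero in $D$, where $\Theta=\upsilon\widehat\Delta$ for some unit $\upsilon\in\mathbb Z_2[[x]]$. The ring $\mathbb Z_2[[x]]/(2-\Theta)$ is regular local of dimension $h$ and surjects onto $D$, so it equals $D$. (This presentation of $D$ is known; cf. [Yo].)

Thus (7) lifts to an identity
$$x_h^M\prod_i\widehat V_i^c=\sum_ia_i\widehat V_i^{n_i}+b\,(2-\Theta),\qquad a_i,b\in\mathbb Z_2[[x]].\tag{9}$$

**Step 3: extracting one homogeneous component.** Work in the ring of formal sums of homogeneous elements of $\mathbb Q_2[x][1/\Gamma]$, with degrees bounded below. Write $[\,\cdot\,]_j$ for the component of degree $j$.

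The series $2-\Theta$ is invertible in $\mathbb Q_2[[x]]$. The series $\widehat V_i$ has an inverse whose components lie in $\mathcal P[1/V_i]$. Dividing (9) by $(2-\Theta)\prod_i\widehat V_i^{n_i}$ shows that every component of
$$Y=\frac{x_h^M}{(2-\Theta)\prod_i\widehat V_i^{n_i-c}}$$
lies in $\Lambda'[1/2]+\Lambda$.

Put $y=x_h^M/\prod_iV_i^{n_i-c}$ and $U=\prod_i(V_i/\widehat V_i)^{n_i-c}$. Then $Y=yU\sum_{j\ge0}2^{-j-1}\Theta^j$. Since $\Theta$ starts in degree $w$,
$$2^{s+1}[Y]_{\deg y+sw}=yP,\qquad\text{where }P=\sum_{i=0}^s2^i\,[U\Theta^{s-i}]_{sw}\in\Lambda.$$
Because $\Lambda'$ is a direct summand of $\Lambda$, we conclude that
$$yP\in\Lambda\cap\bigl(\Lambda'[1/2]+2^{s+1}\Lambda\bigr)=\mathcal N_s.\tag{10}$$

It remains to replace $P$ by $\Gamma^{3s}$. By (8), each of $\widehat\Delta/\Delta$ and $\widehat V_j/V_j$ has the form $1+\zeta$, where $\zeta$ starts in degree at least $w$ and has components in $\Gamma^{-1}\mathcal P$. A term of degree $iw$ in the expansion of $\upsilon^{s-i}(\widehat\Delta/\Delta)^{s-i}U$ involves at most $i$ such factors $\zeta$. Therefore
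$$[U\Theta^{s-i}]_{sw}=\Delta^{s-i}\Gamma^{-i}P_i,\qquad P_i\in\mathcal P,\quad P_0\in\mathbb Z_2^\times.$$
With $\tau=2/(\Delta\Gamma)$, this reads $P=\Delta^s\sum_{i=0}^sP_i\tau^i$.

Let $\sum_{i=0}^sP_i't^i$ be the inverse of $\sum_{i=0}^sP_it^i$ in $\mathcal P[t]/(t^{s+1})$. Put
$$P'=(\Delta\Gamma)^s\sum_{i=0}^sP_i'\tau^i\in\mathcal P.$$
Then
$$PP'-\Delta^{2s}\Gamma^s\in\Lambda\cap2^{s+1}\mathcal P[1/\Gamma]=2^{s+1}\Lambda,$$
where the equality uses $\Gamma\not\equiv0\pmod2$.

Multiplying (10) by $P'$ gives $\Delta^{2s}\Gamma^sy\in\mathcal N_s$. Hence $\Gamma^{3s}y\in\mathcal N_s$, and (5) proves the theorem. ∎

## 4. An explicit lower bound

Let $I=I_1\sqcup\dots\sqcup I_r$ be a nonempty finite set. Let $\operatorname{Conf}(I)\subset(\mathbb R^d)^I$ consist of the tuples with distinct entries. A *test map of type* $(|I_1|,\dots,|I_r|)$ is a continuous map
$$\Phi:\operatorname{Conf}(I)\times S\bigl((\mathbb R^d)^I\bigr)\to\mathbb R^N\setminus\{0\}$$
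with two properties:

* $\Phi(p,-v)=-\Phi(p,v)$;
* $\Phi$ is invariant under the permutations of each $I_i$, acting simultaneously on $p$ and $v$.

**Lemma 6.** Let $f:\mathbb R^d\to\mathbb R^N$ be $(k,\ell)$-regular. Suppose the blocks $I_i$ can be divided into two families, with unions $I'$ and $I''$, such that $|I'|\le k/2$ and $|I''|\le\ell$. Then a test map of this type exists.

*Proof.* Let $\rho=\rho(p)$ be one third of the minimum of 1 and the distances between the entries of $p$. Set
$$\Phi(p,v)=\sum_{\iota\in I'}\bigl(f(p_\iota+\rho v_\iota)-f(p_\iota-\rho v_\iota)\bigr)+\sum_{\iota\in I''}df_{p_\iota}(v_\iota).$$
The symmetries are clear. After the terms with $v_\iota=0$ are deleted, all the points involved are distinct. So $\Phi(p,v)=0$ would be a nontrivial affine dependence, contradicting $(k,\ell)$-regularity. ∎

**Proposition 7.** Let $d\ge2$, $r\ge1$ and $m,m_1,\dots,m_r\ge0$ be integers. Put
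$$q=\sum_i2^{m_i},\qquad\sigma=\sum_im_i,\qquad s=\sigma\lfloor\log_2(qd/2)\rfloor.$$
Let $\kappa=0$ if $r=1$, and $\kappa=2^{\sigma+1}-1$ if $r>1$. Set
$$\delta=\sigma+5+(6+9\kappa)s .$$
If there is a test map of type $(2^{m+m_1},\dots,2^{m+m_r})$ into $\mathbb R^N$, then
$$N\ge2^m(2q-r)(d-\delta).$$

The loss $\delta$ does not depend on $m$. This is what makes Theorem 1(b) and (c) uniform in $k$ and $\ell$.

*Proof.* Fixing $p$ and applying the classical Borsuk–Ulam theorem gives $N\ge2^mqd$. This suffices if $d<2\delta$. So assume $d\ge2\delta$, and put
$$n=\lfloor d/2\rfloor,\qquad n_0=\lfloor d/4\rfloor,\qquad c=\lceil(\sigma+1)/2\rceil,$$
$$L=3s\kappa,\qquad b=n-c-3s,\qquad a=b-L.$$
Using $2n\ge d-1$, $4n_0\ge d-3$ and $2c\le\sigma+2$, we obtain
$$n_0>c+3s,\qquad 2a-2-L\ge d-\delta>0.\tag{11}$$

**Step 1: a product of spheres.** Let $A$ be the elementary abelian 2-group whose space of characters has the ordered basis
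$$x_{01},\dots,x_{0m};\quad x_{11},\dots,x_{1m_1};\quad\dots;\quad x_{r1},\dots,x_{rm_r};\quad T.$$
Define subspaces of characters, allowing $j=0$, by
$$B_{0j}=\langle x_{01},\dots,x_{0j}\rangle,\qquad B_0=B_{0m},$$
$$B_{ij}=B_0+\langle x_{i1},\dots,x_{ij}\rangle,\qquad B_i=B_{im_i}\qquad(i\ge1).$$
Put $I_i=A/B_i^\perp$. Then $|I_0|=2^m$, and $|I_i|=2^{m+m_i}$ for $i\ge1$. We use $I_1,\dots,I_r$ as the blocks of the test map.

For a set $\Sigma$ of characters, let $\mathbb R[\Sigma]$ be the span of the functions $(-1)^\chi$, $\chi\in\Sigma$, on $A$. The group acts by translation, so $\mathbb R[\Sigma]\cong\bigoplus_{\chi\in\Sigma}\mathbb R_\chi$. If $B$ is a subspace, then $\mathbb R[B]$ consists of all functions on $A/B^\perp$, and $\mathbb R[\chi+B]=(-1)^\chi\,\mathbb R[B]$.

Define
$$W_{ij}=\mathbb C\otimes\mathbb R[x_{ij}+B_{i,j-1}],\qquad W_*=\bigoplus_{i=1}^r\mathbb C\otimes\mathbb R[T+B_i],$$
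$$X_0=\prod_{j=1}^mS(n_0W_{0j}),\qquad X=X_0\times\prod_{i\ge1,\ j}S(nW_{ij})\times S(nW_*).$$
Regard $\mathbb C^n$ as a subspace of $\mathbb R^d$. A point of $X$ consists of:

* a point $\xi\in X_0$;
* nonzero functions $u_{ij}:A\to\mathbb C^n$, whose pointwise norms $|u_{ij}|$ lie in $\mathbb R[B_{i,j-1}]$;
* functions $(-1)^Tv_i$, where the $v_i:I_i\to\mathbb C^n$ together form a unit vector $v$, for the evident choice of norm on $nW_*$.

**Step 2: an equivariant map.** Suppose first that $m\ge1$. Let $\Omega\subset(\mathbb R^d)^{I_0}$ consist of the tuples in which *at least one* entry differs from all the others.

The complement of $\Omega$ is a union of linear subspaces, indexed by the partitions of $I_0$ without singletons. Each has codimension at least $d2^{m-1}$. Hence $\Omega$ is $(d2^{m-1}-2)$-connected.

The group $I_0$ acts freely on $X_0$: a nonzero element $g$ acts as $-1$ on $W_{0j}$ for the least $j$ with $x_{0j}(g)\ne0$. Moreover,
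$$\dim X_0=2n_0(2^m-1)-m\le d2^{m-1}-1.$$
So there is an equivariant map $X_0\to\Omega$, written $\xi\mapsto\omega_\xi$. Define $\eta_\xi\in\mathbb R[B_0]$ by
$$\eta_\xi(g)=\min_{g'\in I_0\setminus\{g\}}|\omega_\xi(g)-\omega_\xi(g')|.$$
By the definition of $\Omega$, this function is not identically zero. If $m=0$, take $\omega_\xi=0$ and $\eta_\xi=1$.

Subtracting from $\eta_\xi$ and from each $|u_{ij}|$ its mean value gives an equivariant map
$$\Psi:X\to\mathbb R[B_0\setminus0]\oplus\bigoplus_{i\ge1,\ j}\mathbb R[B_{i,j-1}\setminus0].$$
Let $Z=\Psi^{-1}(0)$. At each point of the compact set $Z$, the functions $\eta_\xi$ and $|u_{ij}|$ are positive constants.

Fix a vector $e_0\in\mathbb R^d$ and a number $\varepsilon>0$. On $Z$, define
$$p_i(g)=i\,e_0+\omega_\xi(g)+\sum_{j=1}^{m_i}\varepsilon^ju_{ij}(g)\qquad(1\le i\le r,\ g\in I_i).$$
If $e_0$ is long enough and $\varepsilon$ is small enough, these points are distinct everywhere on $Z$:

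* Points with different $i$ are separated by the term $i\,e_0$.
* If $g,g'\in I_i$ have different images in $I_0$, they are separated by $\omega_\xi$, since $\eta_\xi$ has a positive lower bound on $Z$.
* Otherwise, let $j$ be least with $x_{ij}(g)\ne x_{ij}(g')$. Then $p_i(g)-p_i(g')=2\varepsilon^ju_{ij}(g)+O(\varepsilon^{j+1})\ne0$.

An element $g\in A$ permutes each $I_i$ and also multiplies $v$ by $(-1)^{T(g)}$. Therefore $\Phi(p,v)$ defines a nowhere zero equivariant map $Z\to N\mathbb R_T$. Extend it to an equivariant map $\phi:X\to N\mathbb R_T$, using Tietze's theorem and averaging. The pair $(\phi,\Psi)$ has no zero on $X$.

The target of $\Psi$ has $\sigma+1$ summands. Each is a sum of distinct representations $\mathbb R[x_{ij}+B_{i,j-1}]$ with $i\ge0$. Since $2c\ge\sigma+1$, this target embeds in $\bigoplus cW_{ij}$.

Put $K=\lceil N/2^{m+1}\rceil$. After enlarging the target and normalizing, we have an equivariant map
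$$X\to S\Bigl(2^mK\,\mathbb C_T\oplus\bigoplus_{i\ge0,\ j}cW_{ij}\oplus cW_*\Bigr).\tag{12}$$

**Step 3: applying Theorem 4.** For parameters $t_1,t_2,\dots$, define
$$\varphi_0(t)=t,\qquad\varphi_j(t)=\varphi_{j-1}(t)\bigl(\varphi_{j-1}(t)-\varphi_{j-1}(t_j)\bigr).$$
By induction, $\varphi_j$ is homogeneous of degree $2^j$ and monic of that degree in $t$. Modulo 2 it is additive in $t$ and equals $\prod_{\chi\in\langle t_1,\dots,t_j\rangle}(t+\chi)$. This is the classical recursion for the Dickson and Mùi invariants, read over $\mathbb Z$.

Let $\varphi_{0j}$ be these polynomials for the parameters $t_j=x_{0j}$. Put
$$V_{0j}=\varphi_{0,j-1}(x_{0j}),\qquad z_{ij}=\varphi_{0m}(x_{ij})\quad(i\ge1),\qquad z=\varphi_{0m}(T).$$
From now on, $i$ ranges over $1,\dots,r$. Let $\varphi_{ij}$ be the polynomials for the parameters $t_j=z_{ij}$. Put
$$V_{ij}=\varphi_{i,j-1}(z_{ij}),\qquad V_*=\prod_{i}\varphi_{im_i}(z).$$
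The polynomials $V_{0j},V_{ij},V_*$ form a triangular system in the original variables. Modulo 2, they are the products of the characters of $W_{0j},W_{ij},W_*$ respectively. The polynomials $V_{ij},V_*$ also form a triangular system in the variables $z_{ij},z$.

If $r=1$, let $G=1$. If $r>1$, let $G$ be the product of all nonempty sums of distinct elements among the $z_{ij}$ and $z$. In either case $G$ has degree $\kappa$ in these variables and is nonzero modulo 2. Set
$$\Gamma=G\,V_*\prod_{i,j}V_{ij}\prod_jV_{0j}.$$
The hypotheses of Theorem 4 hold with $\Delta=\Gamma$ if $r=1$, and with $\Delta=G\prod_jV_{0j}$ if $r>1$.

Apply that theorem to (12), and cancel the factors $V$ using (5). This gives
$$G^{3s}T^{2^mK}\in\bigl(2^{s+1},\ V_{0j}^{\,n_0-c-3s},\ V_{ij}^b,\ V_*^b\bigr).$$

Now set all $x_{0j}=0$. By (11), the generators involving $V_{0j}$ vanish. Also, $z_{ij}$ and $z$ become $x_{ij}^{2^m}$ and $T^{2^m}$. The subring generated by these powers is a direct summand of $\mathbb Z_2[x_{ij},T]$, as a module over itself. Hence
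$$G^{3s}z^K\in(2^{s+1},V_{ij}^b,V_*^b)\subset\mathbb Z_2[z_{ij},z].$$
Lemma 3, applied in the variables $z_{ij},z$, gives
$$z^{K+L}\in\mathfrak a:=(2^{s+1},V_{ij}^a,V_*^a).\tag{13}$$

**Step 4: a coefficient of small valuation.** We claim that
$$z^{K_0}\notin\mathfrak a,\qquad\text{where }K_0=aq+(a-1)(q-r)-1.\tag{14}$$
Expand in Laurent series in $1/z$ over $\mathbb Z_2[z_{ij}]$. For $a'\ge1$,
$$\varphi_{ij}(z)^{-a'}=\sum_{l\ge0}\binom{a'+l-1}{l}V_{ij}^l\,\varphi_{i,j-1}(z)^{-2a'-l}.$$
Iterating from $j=m_i$ down to $j=1$ gives integers $C_{\mathbf l}$ such that
$$V_*^{-a}=\sum_{\mathbf l=(l_{ij})}C_{\mathbf l}\Bigl(\prod_{i,j}V_{ij}^{l_{ij}}\Bigr)z^{-aq-\sum2^{j-1}l_{ij}}.$$

Since $\sum_{i,j}2^{j-1}=q-r$, a term contributes to the coefficient of $z^{-1}$ in $z^{K_0}V_*^{-a}$ only if
$$\sum_{i,j}2^{j-1}\bigl(l_{ij}-(a-1)\bigr)=0.$$
In that case, either some $l_{ij}\ge a$, or all $l_{ij}=a-1$. So modulo the ideal $(V_{ij}^a)$, this coefficient equals $C_*\prod V_{ij}^{a-1}$, where
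$$C_*=\prod_{i,j}\binom{2^{m_i-j}(2a-1)-1}{a-1}.$$
Here we used that, when all $l_{ij}=a-1$, the exponent $a'$ at stage $j$ is $2^{m_i-j}(2a-1)-(a-1)$.

There are $\sigma$ binomial coefficients in this product. Each has upper entry less than $2^{m_i}a\le qd/2$. By Kummer's theorem, the 2-adic valuation of $\binom uv$ is at most $\log_2u$. Hence $2^{s+1}\nmid C_*$.

Suppose $z^{K_0}\in\mathfrak a$. Divide by $V_*^a$ and take the coefficient of $z^{-1}$. This gives $C_*\prod V_{ij}^{a-1}\in(2^{s+1},V_{ij}^a)$. By the basis of Section 2, this forces $2^{s+1}\mid C_*$, a contradiction. This proves (14).

By (13) and (14), $K+L>K_0$. Either $L=0$, or $2q-r\ge r\ge2$. In both cases,
$$K-1\ge K_0-L\ge(2q-r)(a-1)-L\ge(2q-r)\bigl(a-1-\tfrac L2\bigr).$$
Finally, the definition of $K$ and (11) give
$$N>2^{m+1}(K-1)\ge2^m(2q-r)(2a-2-L)\ge2^m(2q-r)(d-\delta).\qquad∎$$

## 5. Proofs of the main results

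Put $k'=\lfloor k/2\rfloor$. Since $k-\alpha(k)=2k'-\alpha(k')$, we have
$$\mu=2(k'+\ell)-\alpha(k')-\alpha(\ell).$$
In each case below, Lemma 6 supplies the test map needed for Proposition 7.

**Proof of Theorem 1(a).** Take $m=0$. Let the $m_i$ list the exponents in the binary expansion of $k'$, followed by those of $\ell$. Then $2q-r=\mu$ and $\delta=O_{k,\ell}(\lambda)$. ∎

**Proof of Theorem 1(b).** Put $\beta=\lfloor\sqrt\lambda\rfloor\ge1$. Let $m\ge0$ be least such that
$$q_1=\lfloor k'/2^m\rfloor\quad\text{and}\quad q_2=\lfloor\ell/2^m\rfloor$$
are both less than $2^\beta$. Let the $m_i$ list the binary exponents of $q_1$, followed by those of $q_2$. Then
$$1\le q<2^{\beta+1},\qquad r\le2\beta,\qquad\sigma\le\beta(\beta-1)\le\lambda-\beta.$$
It follows that $s\le2\lambda^2$ and $\kappa\le2^{1-\beta}d$. Hence $\delta/d=O(\lambda^22^{-\beta})$, with an absolute constant. We may assume $\delta\le d$, since otherwise the claim is trivial for large enough $C$.

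If $m=0$, then $2q-r=\mu$. If $m>0$, then $q\ge2^{\beta-1}$ by minimality of $m$, and $\mu\le2^m(2q+4)$. Thus
$$\frac{2^m(2q-r)}\mu\ge\frac{2q-2\beta}{2q+4}\ge1-(\beta+2)2^{1-\beta}.$$
In both cases, Proposition 7 gives $N\ge\mu d\,\bigl(1-O(\lambda^22^{-\sqrt\lambda})\bigr)$. ∎

**Proof of Theorem 1(c).** Here $k'+\ell=2^j$ and $\mu=2^{j+1}-1$. We may assume $d>12\lambda^2$, so $\lambda\ge2$.

Take $r=1$, $m_1=\min(j,\lfloor\lambda\rfloor)$ and $m=j-m_1$. Then $\kappa=0$ and $s\le\lambda(2\lambda-1)$, so
$$\delta\le12\lambda^2-5\lambda+5\le12\lambda^2-1.$$
If $m=0$, then $2q-1=\mu$. If $m>0$, then $2q>d$, so $2^m(2q-1)\ge\mu(1-1/d)$. In both cases,
$$N\ge\mu(d-\delta-1)\ge\mu(d-12\lambda^2).\qquad∎$$

**The numerical example.** Take $d=1023$, $r=1$ and $m_1=2$. Then $s=20$ and $\delta=127$. For $k=2^{m+3}$, Proposition 7 gives $N(1023,k)\ge2^m\cdot7\cdot896=784k$.

**Proof of Corollary 2.** Parts 1 and 2 follow from Theorem 1(b) and (a) respectively, together with (4) and $\alpha(k)\le1+\log_2k$.

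For part 3, Theorem 1(b) gives the lower bound. The upper bound is the usual general position argument (cf. [Sto]). Let $f$ be the map whose coordinates are all monomials of degree at most $2(k+\ell)$. By Hermite interpolation, its values at $k+\ell$ distinct points, together with its first partial derivatives at $\ell$ of them, are linearly independent.

The union of the spans of these vectors is a semialgebraic cone of dimension at most
$$N_0=(d+1)k+(2d+1)\ell.$$
The kernel of a generic linear map to $\mathbb R^{N_0}$ meets this cone only at the origin. Composing $f$ with such a map gives $N(d,k,\ell)\le N_0$, and $N_0\sim(k+2\ell)d$. ∎
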